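\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\del}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\define}[1]{\textbf{#1}}

\begin{document}
\title[Taut foliations and bounded volume]{Foliations, short geodesics, and homology spheres of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

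\begin{abstract}
We prove that for every $V$, all but finitely many hyperbolic integer homology spheres of volume at most $V$ admit cooriented taut foliations. The L-space conjecture therefore holds for all but finitely many of them, and only finitely many can be L-spaces. The same finiteness holds for rational homology spheres whose first homology has a given squarefree order, and it fails without the word `squarefree.' As an application, there are only finitely many hyperbolic L-space knots of given genus and bounded volume.

The foliations are built from Thurston norm minimizing surfaces in the complement of the short geodesics, by two Dehn filling theorems which allow any number of cusps and make no fibering assumption.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about constructing taut foliations on a closed $3$-manifold $M$ which has no homology to build them from. When $M$ is irreducible and $b_1(M)>0$, every norm minimizing surface is a leaf of a taut foliation \cite{Gab83}, and the Thurston norm organizes these foliations and the flows transverse to them. Landry, Minsky, and Taylor \cite{LMT} showed how much of the dynamical picture of a fibered face persists for surfaces that are not fibers. A rational homology sphere has no such surfaces at all. Here the \emph{L-space conjecture} \cite{BGW,Juh15} predicts that, for irreducible $M$, the following are equivalent:
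\begin{itemize}
\item $M$ admits a cooriented taut foliation;
\item $\pi_1(M)$ is left-orderable;
\item $M$ is not a Heegaard Floer L-space.
\end{itemize}
For integer homology spheres, Ozsv\'ath and Szab\'o conjectured that $S^3$ and the Poincar\'e sphere are the only irreducible L-spaces. Their conjecture has been reduced to the hyperbolic case \cite{Eft,HRW}. Together, the two conjectures say that every hyperbolic integer homology sphere has all three properties.

We prove that below any bound on volume there are at most finitely many exceptions. The guiding idea is that a manifold with short geodesics and small first homology is \emph{close} to having positive first Betti number, and that Gabai's construction is flexible enough to make up the difference.

\subsection{Manifolds of bounded volume}
Our main theorem is the following.

\begin{thm}[Taut foliations]\label{th:main}
Let $V>0$ and let $D\ge1$ be a squarefree integer. All but finitely many closed orientable hyperbolic $3$-manifolds $M$ with $\mathrm{vol}(M)\le V$ and $|H_1(M;\Z)|=D$ admit a cooriented taut foliation.
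\end{thm}

\begin{remark}
The hypothesis on $D$ cannot be dropped. There are hyperbolic knots in $S^1\times S^2$ with lens space surgeries \cite{BBL}, and every surgery on such a knot which is a rational homology sphere is an L-space \cite{RR}. If the winding number is $w$, the integral surgeries give infinitely many hyperbolic L-spaces of bounded volume with $|H_1|=w^2$.
\end{remark}

\begin{thm}[Homology spheres]\label{th:spheres}
For every $V$, all but finitely many hyperbolic integer homology spheres of volume at most $V$ admit a cooriented taut foliation, have left-orderable fundamental group, and are not L-spaces.
\end{thm}

It has also been conjectured that there are only finitely many L-space knots of each genus \cite{HW,BM}. We obtain this for hyperbolic knots under a bound on volume.

\begin{thm}[L-space knots]\label{th:knots}
For every $g$ and $V$, there are only finitely many hyperbolic L-space knots in $S^3$ of genus $g$ and volume at most $V$.
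\end{thm}

We do not know how to remove the volume bound from these theorems, and we do not identify the finite exceptional sets. The conjectures themselves are thus not settled here.

\subsection{Dehn filling}
Let $N$ be a hyperbolic $3$-manifold with boundary tori $T_1,\dots,T_k$, each with a fixed flat metric, and write $N(\mu)$ for its filling along slopes $\mu=(\mu_1,\dots,\mu_k)$. An infinite family as in Theorem~\ref{th:main} contains a sequence of long fillings of a single $N$, and the bound on homology places these fillings in one of two situations. We prove a theorem for each.

\begin{thm}[Long boundary slopes]\label{th:long}
For every $N$ and $D$ there is a constant $L$ with the following property. Suppose that $N(\mu)$ is a rational homology sphere and that each $\mu_i$ has length at least $L$. Suppose that there is a nonzero $\beta\in H^1(N;\Z)$ such that, for each $i$, either
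\begin{enumerate}
\item $\beta(\mu_i)=0$, or
\item $0<|\beta(\mu_i)|\le D$ and the slope on $T_i$ annihilated by $\beta$ has length at least $L$.
\end{enumerate}
Then $N(\mu)$ admits a cooriented taut foliation.
\end{thm}

\begin{thm}[Null-homologous slopes]\label{th:split}
Suppose that $b_1(N)=k$ and that each $T_i$ contains a slope $\lambda_i$ which is zero in $H_1(N;\Z)$. There is a neighborhood of $(\lambda_1,\dots,\lambda_k)$ in $(\R P^1)^k$ such that, for every $\mu$ in this neighborhood with $\mu_i\ne\lambda_i$ for all $i$, the manifold $N(\mu)$ admits a cooriented taut foliation.
\end{thm}

For instance, if a hyperbolic link in a homology sphere has all linking numbers zero, then its $(1/n_1,\dots,1/n_k)$ surgery has a taut foliation once every $|n_i|$ is large, whatever the signs and relative sizes of the $n_i$.

\subsection{Connections to earlier work}
The closest precedent is the theorem of Li and Roberts \cite{LR} that, for a nontrivial knot in $S^3$, all slopes near the longitude are realized by taut foliations. For fibered manifolds such results are due to Roberts \cite{Rob} and, with several boundary components, to Kalelkar--Roberts \cite{KR15}. More recently, Massoni and Zung \cite{MZ} studied the boundary multislopes of foliations transverse to a fixed flow, and showed that interior points of this set give taut foliations on the fillings. Dunfield \cite{Dun} tested the L-space conjecture on over $300{,}000$ manifolds of small volume.

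What Theorem~\ref{th:main} requires beyond this is control of several cusps at once in an arbitrary $N$. The limiting slopes may be irrational, and the limiting surfaces may be planar, in which case they cannot be perturbed freely.

We borrow several ideas. Spiraling and the insertion of commutators come from Gabai \cite{Gab83,Gab92}. Transporting a perturbation along leaves to a curve with holonomy comes from Eliashberg--Thurston \cite{ET}. The growth estimate in Lemma~\ref{lem:handle} is a discrete form of an argument of Plante \cite{Pla}. The paper \cite{LMT} suggested looking at non-fibered surfaces and the classes that spin toward them, but we do not use its theorems.

\subsection{Outline of paper}
Section~\ref{sec:back} collects background. In Section~\ref{sec:mono} we refine Gabai's construction so as to control the direction of holonomy along chosen sutures. Theorems~\ref{th:long} and~\ref{th:split} are proved in Sections~\ref{sec:long} and~\ref{sec:split}. Section~\ref{sec:apps} deduces Theorems~\ref{th:main}, \ref{th:spheres}, and~\ref{th:knots}.

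\section{Foliations, sutured manifolds, and normal surfaces}\label{sec:back}

All $3$-manifolds are compact and oriented, and \emph{hyperbolic} means that the interior has a complete hyperbolic metric of finite volume. We identify $H^1(X)$ with $H_2(X,\del X)$ and write $x$ for the Thurston norm. If $X$ has $k$ boundary components, all tori, and $b_1(X)=k$, then every closed orientable surface in $X$ separates.

\subsection{Foliations}
Foliations are topological, cooriented, and of codimension one. A foliation of a closed manifold is \define{taut} if every leaf meets a closed transversal. A leaf which meets no closed transversal is a torus \cite{Goo}, so capping off with meridian disks gives the following.

\begin{lemma}\label{lem:fill}
Let $\FF$ be a foliation of $X$ with no torus leaves, transverse to $\del X$, which meets each boundary torus $T_i$ in circles of slope $\mu_i$. Then $X(\mu)$ has a taut foliation.
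\end{lemma}

We use two ways of modifying a foliation. A \define{fence} is an embedded transverse rectangle $\alpha\times[a,b]$ in which each $\alpha\times\{t\}$ is a properly embedded arc in a leaf. To \define{shear} by $\varphi\in\mathrm{Homeo}_+[a,b]$ is to cut along the fence and reglue by $\id\times\varphi$. A leaf of the boundary foliation which crosses the fence is then displaced by $\varphi$ or $\varphi^{-1}$, according to the direction of crossing.

A \define{box} is an embedded $Y\times[0,1]$, where $Y$ is a one-holed torus and each $Y\times\{t\}$ lies in a leaf. It is \define{tethered} if it meets $\del X$ in a single rectangle $(\text{arc of }\del Y)\times[0,1]$, which we call its \define{gate}.

\begin{lemma}\label{lem:comm}
Every $f\in\mathrm{Homeo}_+[0,1]$ can be written as $vu^{-1}$ with $u,v>\id$ on $(0,1)$, and hence as a commutator $wuw^{-1}u^{-1}$. A tethered box can be refoliated, without changing the foliation along its frontier, so that the holonomy across its gate is $f$ and every leaf of the box meets the gate.
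\end{lemma}

\begin{proof}
Choose $u>\max(\id,f^{-1})$ on $(0,1)$ and put $v=fu$. Both $u$ and $v$ are conjugate on $(0,1)$ to a positive translation, so they are conjugate to each other. For the last statement, use the foliated $I$-bundle over $Y$ with holonomies $w$ and $u$.
\end{proof}

\subsection{Sutured manifolds}
We follow the terminology of \cite{Gab83}. All sutures will be annuli, and all product annuli will be incompressible. A sutured manifold is \define{reduced} if each product annulus is parallel to a suture. A decomposing surface $F$ in $(G,\gamma)$ is \define{groomed} if it meets each component $P$ of $R(\gamma)$ either in parallel, coherently oriented, nonseparating circles, or in arcs which meet each component of $\del P$ with a single sign. We need three standard facts about a taut sutured manifold.

\begin{enumerate}
\item[(S1)] Decomposition along product disks and product annuli preserves tautness \cite[Lemma 3.12]{Gab83}. After finitely many decompositions along product annuli, every component is reduced \cite[Section 2]{Juh10}.
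\item[(S2)] Each nonzero class in $H_2(G,\del G;\Z)$ is represented by a groomed surface giving a taut decomposition \cite[Lemma 0.7]{Gab87}. Decomposition along any one of its components is also taut.
\item[(S3)] Suppose that $G$ is connected, reduced, and not a product. Decompose it tautly along a connected nonseparating surface, decompose along product annuli as in (S1), and pass to a non-product component. This operation cannot be repeated indefinitely, since it lowers the complexity used to construct hierarchies; see \cite[Section 4]{Gab83} and \cite[Section 4]{Sch}.
\end{enumerate}

\subsection{Least weight surfaces}
Fix a triangulation of an irreducible, $\del$-irreducible manifold $X$. Consider oriented surfaces which are incompressible, $\del$-incompressible, norm minimizing, and have no null-homologous union of components. Such a surface is \define{lw-taut} if it is normal and meets the $1$-skeleton as few times as possible among all such surfaces in its homology class.

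\begin{theorem}[{Tollefson--Wang \cite[Section 3]{TW}}]\label{th:TW}
There are finitely many rational polyhedral cones of normal coordinates, each with a linear map to $H_2(X,\del X;\R)$, whose nonzero integral points are exactly the lw-taut surfaces, mapped to their homology classes. Each nonzero integral class has an lw-taut representative, and one of the cones contains all of its lw-taut representatives.
\end{theorem}

\section{Monotone foliations}\label{sec:mono}

Gabai's construction gives little information about holonomy around the sutures. In this section we show that its direction can be prescribed, provided that no planar surface is in the way.

Let $(G,\gamma)$ be a taut sutured manifold with $\del G\neq\emptyset$, in which $R(\gamma)$ has no closed components and every closed orientable surface separates. A \define{marking} is a set of sutures, called \define{marks}, with an orientation of the core of each, such that:
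\begin{itemize}
\item[$(*)$] no properly embedded, connected, oriented planar surface in $G$ has as its boundary a nonempty union of positively oriented copies of cores of marks.
\end{itemize}
These orientations need not be the ones induced by $R_+(\gamma)$. A foliation of $G$ is \define{monotone} if it is tangent to $R(\gamma)$ with the given coorientation, restricts to a suspension on each suture, and satisfies:
\begin{enumerate}
\item[(M1)] the holonomy $h$ around each mark has $h\ge\id$, in the order given by the coorientation;
\item[(M2)] no leaf is a torus, and the closure of every leaf contains a compact leaf;
\item[(M3)] only finitely many compact leaves miss all the unmarked sutures.
\end{enumerate}

\begin{proposition}[Monotone foliations exist]\label{prop:mono}
Every marked sutured manifold has a monotone foliation.
\end{proposition}

We first find a class to decompose along.

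\begin{lemma}\label{lem:class}
If $G$ is connected and is not a ball, then some nonzero $y\in H^1(G;\Z)$ is nonnegative on every mark.
\end{lemma}

\begin{proof}
This is clear if the marks do not span $H_1(G;\R)$, so suppose that they do. If $g\ge1$ is the total genus of $\del G$, then $b_1(G)\ge g$, while disjoint curves span a subspace of $H_1(\del G;\R)$ of dimension at most $g$. So the span of the marks in $H_1(\del G;\R)$ has dimension $g$ and maps isomorphically to $H_1(G;\R)$. In particular the marks cut $\del G$ into planar pieces.

Direct the edges of the dual graph of this decomposition using the orientations of the marks and of $\del G$. By $(*)$ no vertex is a sink, so there is a directed cycle. This gives a closed curve in $\del G$ which crosses some mark and crosses marks in only one direction. Intersection number with this curve, suitably signed and scaled, is the required class.
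\end{proof}

\begin{lemma}[Reassembly]\label{lem:glue}
Let $F\subset G$ be either a product annulus, or a connected groomed surface with nonempty boundary whose class is nonnegative on every mark. Suppose that decomposing along $F$ gives a taut $(G',\gamma')$. Then $G'$ can be marked so that a monotone foliation of $G'$ yields one of $G$.
\end{lemma}

\begin{proof}
Regluing the two copies of $F$ in $G'$ gives a copy of $G$ whose horizontal boundary is a staircase. If $P$ is a component of $R(\gamma)$ and $J=F\cap P$, the staircase consists of $P$ cut along $J$, which we denote by $P|J$, and a vertical strip $J\times[0,1]\subset\gamma'$, which we call the \emph{riser}. The \emph{low side} of $J$ is the side on which $F$ continues smoothly into $P$. When $J$ is a separating circle, which happens only for a product annulus, let $P^-$ be the component of $P|J$ on the low side. Call $P^-$ \emph{rigid} if it is planar, all circles of $\del P^-\ssm J$ lie on marks, and the orientations of these marks all agree, or all disagree, with that of $\del P^-$.

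\medskip\noindent\emph{The marking.}
A mark of $G$ which $F$ does not cross is divided by circles of $\del F$ into sutures of $G'$. Mark these, with the same orientation. If $P^-$ is rigid, also mark the riser, oriented so as to be homologous in $P^-$ to the sum of the marks on $\del P^-$. A planar surface violating $(*)$ in $G'$ could be extended by parallel copies of the rigid pieces to violate $(*)$ in $G$. So this is a marking.

\medskip\noindent\emph{The foliation.}
Take a monotone foliation of $G'$ and reglue along $F$. It remains to fill in each staircase.

Suppose that $J$ consists of arcs or of nonseparating circles. We spiral as in \cite[Section 5]{Gab83}. Lay a copy of $(P|J)\times[0,1]$ on the staircase, gluing its vertical boundary over the low side of $J$ to the riser. Its vertical boundary over the other side is a new riser. Repeat this infinitely often, and compactify by adding $P$ as a leaf. If $J$ consists of arcs, foliate each layer as a product. If $J$ consists of circles, shear the product along an arc joining the two copies of $J$ in each component of $P|J$, so as to match the holonomy of the riser. In both cases the layers have trivial holonomy around each circle of $\del P$ which misses $J$, and every leaf entering them accumulates on $P$.

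Suppose that $J$ is a separating circle, and let $f$ be the holonomy of the riser. Attach a single layer $P^-\times[0,1]$, foliated as an $I$-bundle with holonomy $f$ around $J$.
\begin{enumerate}
\item If $P^-$ meets an unmarked suture, shear the product along an arc from $J$ to that suture.
\item If $P^-$ is rigid, shear along an arc from $J$ to any mark. That mark receives holonomy $f\ge\id$.
\item Otherwise $P^-$ has positive genus, or it meets two marks with opposite orientations relative to $\del P^-$. By Lemma~\ref{lem:comm}, realize $f$ as a commutator on a handle, or by holonomies $u,v>\id$ around those two marks, with trivial holonomy around the remaining marks. Since $u$ has no interior fixed point, each interior leaf of the layer accumulates on $R(\gamma)$.
\end{enumerate}

\medskip\noindent\emph{Verification.}
A mark not crossed by $F$ is now a stack of annuli, each with holonomy $\ge\id$. On a suture crossed by $F$ all crossings have the same sign. The leaf containing $F$ therefore meets it in lines spiraling from one boundary circle to the other, and these lines cut it into foliated strips. The holonomy has no interior fixed point, and its direction is determined by the sign of the crossings. We fix the sign of the duality between $H^1(G)$ and $H_2(G,\del G)$ so that positive crossings give $h\geq\id$. This proves (M1).

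A compact leaf of $G'$ extends either to a compact leaf or to a leaf accumulating on $R(\gamma)$, so the closure of every leaf contains a compact leaf. The only closed leaf that can be created is the union of a product annulus with two pieces $P^-$ of positive genus, which is not a torus. This proves (M2). Finally, an interior leaf of $G'$ that meets an unmarked suture either meets an unmarked suture of $G$ or becomes noncompact. This proves (M3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mono}]
We may assume that $G$ is connected. If it is a ball, its suture is unmarked by $(*)$ and we foliate it by disks. If it is any other product $P\times[0,1]$, take $y$ from Lemma~\ref{lem:class}, identify $(0,1)$ with $\R$, and use the foliated $I$-bundle whose holonomy is translation by $y$.

In general, reduce $G$ by (S1). In each non-product component take $y$ from Lemma~\ref{lem:class} and represent it by a groomed surface as in (S2). This surface crosses marks only positively. It has a nonseparating component $F$, which must have nonempty boundary. Decompose along $F$ and repeat. By (S3) we arrive at products after finitely many steps, and Lemma~\ref{lem:glue} completes the proof.
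\end{proof}

\section{Long boundary slopes}\label{sec:long}

In this section we prove Theorem~\ref{th:long}. We show that a surface with long boundary has a handle near every boundary point, and then use these handles to tilt the boundary of a foliation containing the surface.

\subsection{Handles near the boundary}
Fix a decomposition of $N$ into truncated convex ideal polyhedra \cite{EP}. We recall the following from \cite{Lac,FG}. An essential surface can be isotoped to be normal, and there are finitely many types of normal disk. The dihedral angles assign each normal disk a \emph{combinatorial area}, for which the Gauss--Bonnet formula holds. This area is positive, except that it vanishes for \emph{vertex links} (disks parallel to a boundary face) and \emph{bigons} (disks cutting off an interior edge).

For a normal surface $S$ and one of its disks $d$, let $B(d,r)$ be the set of disks within $r$ steps of $d$, where two disks are one step apart if they meet. In this section $c$ and $C$ denote positive constants which depend only on $N$.

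\begin{lemma}[Nearby handles]\label{lem:handle}
There are $R$ and $L_0$, depending only on $N$, with the following property. Let $S$ be a connected essential normal surface with nonempty boundary, all of whose boundary slopes have length at least $L_0$. Then for every disk $d$, the union of $B(d,R)$ contains a connected subsurface of positive genus which contains $d$.
\end{lemma}

\begin{proof}
First, $|B(d,r)|\le C(r+1)^C$. Indeed, number the disks of each type consecutively, and likewise the arcs of each type in each face. Passing between a disk and one of its arcs changes the number by a map $t\mapsto\pm t+n$, where the sign and $n$ depend only on the two types. So the number of a disk in $B(d,r)$ is, up to sign, that of $d$ plus a signed sum of at most $Cr$ terms from a list of at most $C$ integers. There are polynomially many such sums.

Second, there is $r_0\ge1$, depending only on $N$, such that every disk is within $r_0$ steps of a disk of positive area. A bigon cannot share an arc with a vertex link. A long enough chain of bigons closes up to a tube around an edge, which is not essential. If a large enough ball consists of vertex links, then $S$ has a vertex link parallel to every face of some boundary torus, and the ones nearest to that torus form a closed component of $S$. This is also excluded.

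Given $\eta>0$, the polynomial bound provides an $r\ge r_0$, bounded in terms of $N$ and $\eta$, such that
\[
|B(d,r+1)|\le(1+\eta)\,|B(d,r-r_0)|.
\]
Let $b=|B(d,r)|$ and let $Z$ be a regular neighborhood in $S$ of the union of $B(d,r)$. By the previous paragraph the disks of $B(d,r)$ have total area at least $cb$. The boundary term in the Gauss--Bonnet formula comes from disks along the frontier of $Z$, of which there are at most $\eta b$. Hence $-\chi(Z)\ge cb-C\eta b$. Each circle of $\del Z$ either meets the frontier or is an entire component of $\del S$, so there are at most $C\eta b+Cb/L_0$ of them. For $\eta$ small and $L_0$ large, $Z$ has positive genus.
\end{proof}

\subsection{Proof of Theorem~\ref{th:long}}
Let $I=\{i:\beta(\mu_i)\ne0\}$. This set is nonempty because $N(\mu)$ is a rational homology sphere. Among classes satisfying the hypotheses, choose $\beta$ with $I$ minimal. Let $X$ be obtained from $N$ by filling the tori not indexed by $I$. For large $L$, it is hyperbolic.

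Represent $\beta\in H^1(X)$ by an incompressible norm minimizing surface $\wh S$, without closed components, whose boundary circles on each torus are essential and coherently oriented. The class of any component of $\wh S$ again satisfies the hypotheses. So we may assume that $\wh S$ is connected, and by minimality it meets every torus of $\del X$. Isotope $\wh S$ to meet the filling solid tori in as few meridian disks as possible. Then $S=\wh S\cap N$ is essential in $N$, and all its boundary slopes have length at least $L$. Make it normal.

\medskip\noindent\emph{Choosing handles.}
Let $a$ be a normal arc of $\del\wh S$, lying in a disk $d$. By Lemma~\ref{lem:handle} there is a one-holed torus $Y_a$ in the union of $B(d,R)$ which meets $\del S$ in a single subarc of $a$. Call $a$ \emph{good} if every disk of $B(d,R+1)$ has a neighbor of the same type on its positive side. At most two disks of each type lack such a neighbor, so at most $C$ arcs are not good. If $a$ is good, the regions between neighboring disks form a product over $Y_a$, whose other end defines an embedding $h_a\colon Y_a\to S$.

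We claim that $h_a$ preserves coorientation. If not, a fiber of the product over $a$ has both endpoints on the same side of an annulus of $\del X\ssm\del\wh S$, so it is homotopic rel endpoints into $\wh S$. As $\wh S$ is $\pi_1$-injective, $h_a$ is then homotopic in $\wh S$ to the inclusion. It therefore preserves intersection numbers, which is impossible for an orientation reversing embedding of a one-holed torus.

There is a bound $\Delta$, depending only on $N$, for the number of good arcs $a'$ such that $Y_{a'}\cup h_{a'}(Y_{a'})$ meets a given $Y_a\cup h_a(Y_a)$. Put $\ell=2\Delta+C$. For large $L$, divide each circle of $\del\wh S$ into at least two blocks, each having between $\ell$ and $2\ell$ consecutive arcs. A graph of maximal degree $\Delta$, whose vertices are partitioned into sets of size at least $2\Delta$, has an independent set meeting every part \cite{Hax}. So we may select one good arc in each block so that the sets $Y_a\cup h_a(Y_a)$ are pairwise disjoint. Label the selected arcs $A$ or $B$ so that both labels occur on each circle and no three consecutive arcs have the same label.

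\medskip\noindent\emph{The foliation.}
Thicken $\wh S$ to $\wh S\times[0,3]$. Its complement is a taut sutured manifold. For each arc $a$ labeled $A$, the product between $Y_a$ and $h_a(Y_a)$ is attached to the rest of this sutured manifold along a product disk. Remove these products, and foliate what remains by Proposition~\ref{prop:mono} with no marks. Give the removed pieces and $\wh S\times[0,3]$ their product foliations, and glue. The result is a foliation of $X$ without torus leaves which has pairwise disjoint tethered boxes of two kinds:
\begin{itemize}
\item for $a$ labeled $A$, the union of $Y_a\times[2,3]$, the product above it, and $h_a(Y_a)\times[0,1]$;
\item for $a$ labeled $B$, the box $Y_a\times[0,3]$.
\end{itemize}

\medskip\noindent\emph{Changing the slope.}
Fix $i\in I$. Orient $\mu_i$ so that $m=\beta(\mu_i)>0$. Orient the slope $\lambda$ of $\del\wh S\cap T_i$ so that its inner product with $\mu_i$ in the flat metric is nonnegative.

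The circles $\del\wh S\times\{0,1,2,3\}$ cut $T_i$ into annuli, and the gates cut each of these annuli into strips with product foliations. Let $\Gamma$ be the graph whose vertices are the gates and whose edges are these strips, directed along $\lambda$. Giving every edge weight $1$ defines a cycle whose class is a positive multiple of $\lambda$.

Consider the following directed path in $\Gamma$. From a $B$ gate, travel at levels $[2,3]$ to the next $A$ gate. Leave that gate at levels $[0,1]$ of the next circle of $\del\wh S$, travel to the next $B$ gate, and repeat. This path climbs from one circle of $\del\wh S$ to the next within distance $C\ell$, and it is eventually periodic. So $\Gamma$ has a directed cycle $\nu$ with $n=\beta(\nu)>0$ and length at most $C\ell n$. The class $\mu_i-\frac mn\nu$ is annihilated by $\beta$, and it has positive inner product with $\mu_i$ once $L>C\ell D$. It is therefore a positive multiple of $\lambda$. We conclude that $\mu_i$ is represented by a real cycle in $\Gamma$ with all weights positive.

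Give each strip a nonatomic transverse measure of full support whose mass is its weight. At each gate the total masses on the two sides agree. By Lemma~\ref{lem:comm} we can refoliate the boxes so that the holonomy across each gate matches these measures. The new foliation of $T_i$ has an invariant measure of full support whose homology class is $\mu_i$, so it consists of circles of slope $\mu_i$.

Do this for each $i\in I$. Every leaf that meets a box meets $\del X$, so no torus leaves are created. Lemma~\ref{lem:fill} finishes the proof. \qed

\section{Null-homologous slopes}\label{sec:split}

We now prove Theorem~\ref{th:split}, whose hypotheses are in force throughout this section. The proof has four steps. We orient the $\lambda_i$ so that they define a marking. We choose a norm minimizing surface whose planar components are not too restrictive. We take a monotone foliation containing that surface and remove its compact leaves. Finally, we show that the boundary of the resulting foliation can be perturbed freely.

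\subsection{Step 1: Orienting the slopes}
Let $a_i\in H_2(N,\del N;\Z)$ be the class with boundary $\lambda_i$. These classes form a basis. For $q=\sum q_ia_i$ write $|q|=\sum|q_i|$.

\begin{lemma}\label{lem:orient}
The $\lambda_i$ can be oriented so that no connected planar surface in $N$ has as its boundary a nonempty union of positively oriented copies of the $\lambda_i$.
\end{lemma}

\begin{proof}
The Euler characteristic of a surface has the parity of its number of boundary components, so $x(q)\equiv|q|\pmod 2$ for integral $q$. By \cite{Thu86} there is an integral linear functional $e\le x$ which agrees with $x$ on an open cone. Taking $q$ far inside this cone shows that $e(a_i)=x(q+a_i)-x(q)$ is odd. Orient $\lambda_i$ so that $e(a_i)\ge1$. A surface with $m\geq1$ boundary circles, all positively oriented, then represents a class of norm at least $m$. So it is not planar.
\end{proof}

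Fix these orientations, and fix signs $\ep_i=\pm1$. We will use foliations with leaves whose oriented boundary on $T_i$ consists of copies of $\ep_i\lambda_i$. Thus $\ep_i$ determines the coorientation of the foliation on $T_i$, and the two choices of $\ep_i$ will account for the slopes on the two sides of $\lambda_i$.

\subsection{Step 2: Choosing the surface}
Let $S$ be a surface whose boundary circles on each $T_i$ are copies of $\ep_i\lambda_i$. We say that these circles have \define{sign} $\ep_i$. By Lemma~\ref{lem:orient}, each planar component of $S$ has circles of both signs. Call a circle \define{lonely} if it lies on a planar component and is the only circle of its sign on that component. The construction in Step 3 cannot keep a lonely circle closed, so we need the following.

\begin{proposition}\label{prop:surface}
There is a norm minimizing surface $S$ as above such that every $T_i$ contains a circle of $\del S$ which is not lonely.
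\end{proposition}

\begin{proof}
We use a fixed point argument on a space of lw-taut surfaces. To make their boundary orientations coherent, first form $N^+$ by gluing a copy of $(\text{pair of pants})\times S^1$ to each $T_i$, matching $\lambda_i$ with a boundary circle of the pants. Extend each $a_i$ over $N^+$ by attaching the pants. The Thurston norm is additive along incompressible tori \cite[Proposition 3.5]{EN}, so a class on $N^+$ which restricts to $q$ on $N$ has norm $x(q)+|q|$.

Let $F\subset N^+$ be a norm minimizing surface in the class $c=\sum c_ia_i$, where $\ep_ic_i\ge0$. If $q^1,q^2,\dots$ are the restrictions to $N$ of the classes of its components, the formula for the norm gives $\sum_r|q^r|=|c|$. Hence $\ep_iq^r_i\ge0$ for all $i$ and $r$. Say that a component with class $q$ is \emph{$i$-lonely} if
\[
x(q)=|q|-2,\qquad |q_i|=1,\qquad q_j=0\ \text{ for all } j\ne i\text{ with }\ep_j=\ep_i.
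\]
Since $N$ is hyperbolic, $x(q)>0$ and so $|q|\ge3$. In particular a component is $i$-lonely for at most one $i$. If $f_i$ is the number of $i$-lonely components, it follows that
\begin{equation}\label{eq:lonely}
f_i\le|c_i|\qquad\text{and}\qquad \sum_i f_i\le|c|/3 .
\end{equation}

Let $\Sigma$ be the simplex of real classes $c$ with $\ep_ic_i\ge0$ and $|c|=1$. Triangulate $N^+$, and let $\KK$ be the set of pairs $(c,w)$ such that $c\in\Sigma$ and $w$ is a point of one of the cones of Theorem~\ref{th:TW} mapping to $c$. This is a finite union of compact rational polyhedra. By Theorem~\ref{th:TW} and the density of rational points, each fiber $\KK_c$ is nonempty and convex.

We extend $f_i$ to $\KK$. For a connected two-sided normal surface $Q$, let $n_Q(w)$ be the number of components normally isotopic to $Q$ in the surface with coordinates $w$. The position of one disk of such a component in its stack determines the positions of all the others. The disks match up exactly when $w$ satisfies certain rational linear equations, and the possible positions then form an interval cut out by inequalities linear in $w$. So $n_Q$ extends to a homogeneous function of real $w$ which is continuous on a rational subspace and zero off it. In particular it is upper semicontinuous.

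Any finite collection of these functions is continuous on a neighborhood of $w$ in the smallest rational subspace containing $w$. Linear inequalities among them therefore pass from rational points to real ones. Thus $\sum_Qn_Q(w)\cdot(\text{number of disks of }Q)$ is bounded on $\KK$, and the sum $f_i=\sum n_Q$, taken over $i$-lonely $Q$, converges uniformly. Hence $f_i$ is upper semicontinuous and satisfies \eqref{eq:lonely} on all of $\KK$.

The sets $U_i=\{f_i<|c_i|\}$ form an open cover of $\KK$. Take a subordinate partition of unity $(\rho_i)$ and extend each $\rho_i$ continuously to $\Sigma\times E$, where $E$ is a compact convex set containing every $\KK_c$. Apply Kakutani's fixed point theorem to
\[
(c,w)\longmapsto\{c'\in\Sigma: c'_i=0\text{ unless }\rho_i(c,w)=\min_j\rho_j(c,w)\}\times\KK_c .
\]
A fixed point $(c,w)$ lies in $\KK$, so some $\rho_i$ is positive there. Then $c_i\ne0$, so $\rho_i$ is minimal, and hence every $\rho_j$ is positive. Thus $\bigcap U_i$ is nonempty, and it contains a rational point.

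Clearing denominators gives an lw-taut surface $F$ with $f_i<|c_i|$ for every $i$. Since $c_i\ne0$, we may isotope $F$ to meet the $i$th Seifert piece in $|c_i|$ coherently oriented horizontal pairs of pants. Then $S=F\cap N$ is norm minimizing, and its lonely circles on $T_i$ correspond to the $i$-lonely components of $F$.
\end{proof}

\subsection{Step 3: Removing compact leaves}
Cut $N$ along $S$, and mark every suture using the orientation of $\lambda_i$. Condition $(*)$ holds by Lemma~\ref{lem:orient}. Proposition~\ref{prop:mono} and regluing give a foliation $\FF_0$ of $N$ with finitely many compact leaves, such that the closure of every leaf contains one of them. There are no closed leaves: a closed leaf would be homologous to a union of boundary tori, on which the Euler class of $\FF_0$ vanishes, and so it would be a torus.

Choose a positively oriented closed transversal $\nu_i\subset T_i$ meeting $\lambda_i$ once. The return map to $\nu_i$ in the direction of $\lambda_i$ has a lift $h_i\colon\R\to\R$ whose fixed points correspond to the circle leaves. By (M1),
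\begin{equation}\label{eq:h}
h_i\ge\id,\quad\text{and $h_i$ has a fixed point.}
\end{equation}

A \define{sink} is an embedded transverse annulus in the interior of $N$ such that one boundary circle lies in a leaf, and every other leaf of the induced foliation enters transversely through the second boundary circle and spirals onto the first. A point of $N$ \define{drains} if some path in its leaf joins it to the interior of a sink without meeting the boundary of any sink.

\begin{proposition}\label{prop:drain}
There is a foliation $\FF$ of $N$, transverse to $\del N$ and satisfying \eqref{eq:h}, with a finite disjoint family of sinks such that every point drains and every leaf meets $\del N$.
\end{proposition}

\begin{proof}
We modify $\FF_0$ in disjoint thin neighborhoods of its compact leaves. In each case the compact leaf $Z$ is first replaced by $Z\times[0,1]$, and we refer to the transverse coordinate in a neighborhood as \emph{height}.

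\medskip\noindent\emph{Leaves of positive genus.}
Fix a base point on $\del Z$. Since $Z$ is isolated among compact leaves, its holonomy germs are not all trivial on either side. Nonseparating simple loops generate $\pi_1(Z)$, so on each side one of them, $\gamma$, has nontrivial germ. If $\gamma'$ is a dual loop with $\gamma\gamma'$ simple, then $\gamma'$ or $\gamma\gamma'$ also has nontrivial germ on that side. So there are nonseparating simple based loops $\gamma_0$ and $\gamma_1$, independent in $H_1(Z)/H_1(\del Z)$, with nontrivial germs below and above $Z$ respectively. Orient each so that, on its side, its holonomy moves some points arbitrarily close to $Z$ toward $Z$.

Identify $(0,1)$ with $\R$, and foliate $Z\times[0,1]$ so that the holonomy is by translations, is trivial around $\del Z$, is downward along $\gamma_0$, and is upward along $\gamma_1$. The circles of $\del Z\times[0,1]$ are leaves of the boundary foliation.

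We describe a modification near height $0$. Open $\gamma_0$ at the base point to get a proper arc $\alpha$, whose endpoints bound a short arc $\sigma\subset\del Z$. Push $\gamma_0$ into the interior of $Z$ and off $\alpha$. Parametrize a fence over $\alpha$ by its leaves. In these coordinates let $g$ be the holonomy along $\sigma$ in the direction of the relevant $\lambda_i$. The holonomy along $\gamma_0$ is $\kappa=g^{\pm1}$, and there are arbitrarily small $a<0<b$ with $a<\kappa(a)$ and $\kappa(b)<b$. Choose $\psi$ supported on $[a,b]$, with $\psi>\id$ on $(a,b)$ and $\psi(\kappa(a))>\kappa(b)$. Since $\kappa\psi\kappa^{-1}$ is supported on $[\kappa(a),\kappa(b)]$,
\[
\psi\ge\kappa\psi\kappa^{-1},\quad\text{with strict inequality on }(a,b).
\]
Shear along $\alpha\times[a,b]$ so that $g$ is replaced by $\psi g\psi^{-1}$ if $\kappa=g$, and by $\psi^{-1}g\psi$ if $\kappa=g^{-1}$. By the inequality the new holonomy is at least $g$, and it is strictly larger on every boundary leaf that meets $\alpha\times(a,b)$. Make the corresponding modification near height $1$ using $\gamma_1$. Then $h_i\ge\id$ still holds, and the circles at height $\frac12$ remain leaves. Take $\gamma_0\times[0,\frac13]$ and $\gamma_1\times[\frac23,1]$ as sinks, after tilting their inner boundary circles to be transverse.

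Every point of the open fence $\alpha\times(a,b)$ drains. To see this, follow the fence to $\del N$ and then follow the boundary leaf forward. No circle leaf meets the open fence, so we arrive at a small positive height. From there travel over $Z\ssm\alpha$ to the first sink. The same argument applies near height $1$, following the boundary leaf backward.

\medskip\noindent\emph{Planar leaves.}
By Lemma~\ref{lem:orient}, $Z$ has circles of both signs. It has at least three circles since $N$ is hyperbolic. Choose disjoint arcs, each joining circles of opposite signs, which form a tree having all the circles as vertices. Give $Z\times[0,1]$ the product foliation. Along each arc $e$ shear by a homeomorphism $\varphi_e\ge\id$ which is close to the identity and supported on an interval slightly larger than $[0,1]$. Because the ends of $e$ have opposite signs, the curves $\lambda_i$ cross its fence in the same direction at both ends. So we can shear in the direction that raises the boundary holonomy at both ends, and $h_i\ge\id$ is preserved.

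We require two things of the $\varphi_e$. First, choose distinct heights $t_\delta\in(0,1)$ for the circles $\delta$ of $\del Z$ which are not lonely. The only interior fixed points of $\varphi_e$ are to be the heights $t_\delta$ for which $e$ meets $\delta$. Then $\delta\times\{t_\delta\}$ remains a circle leaf. Since $\delta$ is not lonely, some arc misses it, and so every height in $(0,1)$ is moved by some $\varphi_e$. Second, on some interval $K\subset(0,1)$, all the $\varphi_e$ are to be translation by the same number $s$, which is very small compared to the length of $K$.

Over $K$ the leaves are pieces of the infinite cyclic cover of $Z$ dual to the arcs. This cover has positive genus, because $\chi(Z)<0$ and every boundary circle unwraps in it. A one-holed torus in it gives a box of height $s/2$. Take three disjoint vertical translates of this box whose open height intervals cover $\R/s\Z$. Every leaf through the middle of $K$ then meets the interior of one of them. From any point of an open fence we can reach heights in $(0,1)$ by following a boundary leaf, and then reach the middle of $K$ by crossing suitable arcs.

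Now refoliate each of the three boxes so that its holonomy has no interior fixed point along one generator of the handle and is trivial along the other. This does not affect the foliation outside the box. The first generator gives a sink which meets every interior leaf of the box, and whose circle leaf does not separate the bottom of the box. So every point of an open fence drains.

\medskip\noindent\emph{Conclusion.}
Before shearing, the closure of each leaf contained a compact leaf, and each compact leaf met an open fence. So any point can be joined within its leaf to an open fence, by a path which avoids the boundaries of the sinks since their circle leaves were nonseparating. Stop the path when it first meets an open fence. It follows that every point drains and every leaf meets $\del N$. The components of $S$ were among the compact leaves, so by Proposition~\ref{prop:surface} every $T_i$ retains a circle leaf.
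\end{proof}

\subsection{Step 4: Perturbing the boundary}

\begin{lemma}[Flexibility]\label{lem:flex}
Let $\FF$ be as in Proposition~\ref{prop:drain}. If $h_i'$ are lifts of circle homeomorphisms which are sufficiently $C^0$-close to the $h_i$, then some foliation of $N$ transverse to $\del N$ has return maps $h_i'$ and has no closed leaves.
\end{lemma}

\begin{proof}
Fix a one-dimensional foliation transverse to $\FF$ and tangent to $\del N$ and to the sinks, and call its leaves vertical. Each point of $\nu_i$ is joined to the interior of a sink by an embedded arc in a leaf which is otherwise disjoint from the sinks. Thicken this arc vertically to a fence in $N$ cut along the sinks. By compactness, finitely many such fences have their middle thirds covering all the $\nu_i$. Slide their ends along boundary leaves so that they lie on distinct parallel copies of $\nu_i$. The fences may cross each other.

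Write $h_i^{-1}h_i'$ as a composition of homeomorphisms supported in these middle thirds, in the order in which boundary leaves pass the fences. The factors can be taken as close to the identity as we like, by taking $h_i'$ close to $h_i$. Shear by these factors one at a time. Each shear can be realized in a thin neighborhood of its fence by a foliation that is transverse to the verticals and $C^0$-close to the previous one. As there are only finitely many shears, the leaves starting in the middle third of a later rectangle still cross that rectangle, and they form a fence along which we can shear in turn. At the end the return maps are the $h_i'$.

It remains to reglue along the sinks. The foliations on the two copies of a sink are small perturbations of the original, supported in a fixed compact subset of its interior. So in both of them every leaf but one still spirals onto the circle leaf. Following leaves inward from the transverse boundary defines a homeomorphism which carries one foliation to the other, preserves the verticals, fixes the boundary, and is close to the identity. Reglue by it.

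By compactness, the points of $N$ are joined to $\del N$ by paths of bounded length in leaves of $\FF$. This persists under a small perturbation, so the new foliation has no closed leaves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:split}]
We claim that for every sufficiently large real $t$, the map $h_i$ is as close as Lemma~\ref{lem:flex} requires to a conjugate of translation by $1/t$. By \eqref{eq:h}, its projection to the circle is approximated by a homeomorphism which fixes one point $p$ and moves all others forward. This homeomorphism is conjugate on $S^1\ssm\{p\}$ to unit translation, by a homeomorphism $H\colon\R\to S^1\ssm\{p\}$. Fix a large $n$. For any $t>2n$, extend $H|_{[-n,n]}$ to a homeomorphism $\R/t\Z\to S^1$. Conjugating the unit rotation of $\R/t\Z$ by this extension gives a map which differs from the approximation only near $p$. This proves the claim.

Lemmas~\ref{lem:flex} and~\ref{lem:fill} now give a taut foliation of $N(\mu)$ whenever each $\mu_i$ has direction $t_i\lambda_i+\nu_i$ with $t_i$ sufficiently large. These are the slopes near $\lambda_i$ on the side determined by $\ep_i$. Letting the signs $\ep_i$ vary completes the proof.
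\end{proof}

\section{Bounded volume and L-spaces}\label{sec:apps}

We use Thurston's hyperbolic Dehn filling theorem and the J{\o}rgensen--Thurston theorem \cite{ThuNotes}. The latter says that an infinite set of hyperbolic $3$-manifolds of bounded volume contains a sequence of fillings of one hyperbolic manifold, along a fixed nonempty set of cusps, in which the length of every filling slope tends to infinity.

\begin{proof}[Proof of Theorem~\ref{th:main}]
If the theorem fails, there is a sequence $M_n=N(\mu^n)$ of manifolds without taut foliations, with $|H_1(M_n)|=D$ and with the length of each $\mu_i^n$ tending to infinity. Note that $b_1(N)=k$.

Let $X_i^n$ be the result of filling every torus except $T_i$. Let $a_i^n$ generate $H^1(X_i^n;\Z)\cong\Z$, and regard it as a class on $N$. Then
\[
a_i^n(\mu_j^n)=0\ \text{ for }j\ne i,\qquad D=|a_i^n(\mu_i^n)|\cdot|\mathrm{Tor}\,H_1(X_i^n)| .
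\]
The restriction of $a_i^n$ to $T_i$ is $m$ times a primitive class, where $m$ is the order in $H_1(X_i^n)$ of the slope $\lambda_i^n$ that it annihilates. So $m$ divides both factors of $D$, and since $D$ is squarefree, $m=1$. After passing to a subsequence, we are in one of three cases.

\medskip\noindent\emph{Some $\lambda_i^n$ has length tending to infinity.} Then Theorem~\ref{th:long} applies for large $n$, with $\beta=a_i^n$.

\medskip\noindent\emph{Each $\lambda_i^n$ is constant, and $a_i^n|_{T_j}\ne0$ for some $i\ne j$.} The cup product of $a_i^n$ and $a_j^n$ vanishes on $[\del N]$. It vanishes on each $T_l$ with $l\ne i,j$, where both classes annihilate $\mu_l^n$. It is nonzero on $T_j$, where $a_i^n$ annihilates $\mu_j^n$ and $a_j^n$ does not. So it is nonzero on $T_i$, and $a_j^n|_{T_i}\ne0$.

A nonzero integral class on $T_j$ that annihilates $\mu_j^n$ is large when $n$ is large, while $a_j^n|_{T_j}$ is bounded. Hence the restriction of $\beta=a_i^n+a_j^n$ to $T_j$ tends to infinity, and so does its restriction to $T_i$. These restrictions have divisibility at most $D$, because their values on the filling slopes are nonzero and at most $D$ in absolute value. So the slopes they annihilate have length tending to infinity, and Theorem~\ref{th:long} again applies.

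\medskip\noindent\emph{Each $\lambda_i^n=\lambda_i$ is constant, and $a_i^n|_{T_j}=0$ for all $i\ne j$.} Then $\lambda_i$ is the boundary of the class dual to $a_i^n$, so it is zero in $H_1(N;\Z)$. The slopes $\mu_i^n$ meet $\lambda_i$ between $1$ and $D$ times and become arbitrarily long, so they converge to $\lambda_i$ in $\R P^1$. Theorem~\ref{th:split} applies for large $n$.

\medskip
In each case some $M_n$ has a taut foliation, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:spheres}]
Apply Theorem~\ref{th:main} with $D=1$. The foliations can be made leafwise smooth \cite{Cal}, and a manifold with such a taut foliation is not an L-space \cite{OS04,Bow,KR17}. The fundamental group of an atoroidal manifold with a cooriented taut foliation acts faithfully on the circle, preserving orientation \cite{CD}. Since $H^2(M;\Z)=0$ the action lifts to $\R$, and so the group is left-orderable.
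\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:knots}]
Suppose that there are infinitely many such knots $K_n$. Knots are determined by their complements \cite{GL}. After taking mirrors and passing to a subsequence, we may therefore assume that each $K_n$ has a positive L-space surgery, and that the exteriors are obtained from one hyperbolic manifold by filling every torus except $T_0$ along slopes of length tending to infinity.

The meridians of the $K_n$ give non-hyperbolic fillings, so they lie in a finite set of slopes on $T_0$, and we may assume that they are constant. We may also assume that the longitudes are constant or have length tending to infinity. In either case, for a large prime $p\ge2g-1$ and all large $n$, the manifold $S^3_p(K_n)$ is hyperbolic of volume at most $V$. The lengths of the shortest geodesics of these manifolds tend to zero, so infinitely many of them are distinct. They are L-spaces \cite{OS11} with $|H_1|=p$, and hence have no cooriented taut foliations. This contradicts Theorem~\ref{th:main}.
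\end{proof}

\end{document}
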